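\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Unif}{Unif}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{The bullet problem has a positive critical speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A gun fires once per second with independent random speeds, and bullets that meet annihilate. For speeds uniform on $(0,1)$, we prove that a slow enough first bullet is almost surely caught. The same threshold works for speeds uniform on $\{1/n,\dots,n/n\}$, where only the slowest speed was known to perish. We also give a continuous speed distribution for which slow bullets perish and fast bullets can survive. Whether the critical speed for uniform speeds is less than one remains open.
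\end{abstract}

\maketitle

\section{Introduction}

A gun at the origin fires one bullet per second along the positive half-line. Each bullet keeps its own random speed, and bullets that meet annihilate. For speeds uniform on $(0,1)$, it is conjectured that the first bullet has a critical speed $s_c$ with $0<s_c<1$. Below it the bullet is almost surely caught, and above it the bullet may escape. Dygert, Kinzel, Junge, Raymond, Slivken and Zhu \cite{discrete} found such a transition for any finite set of at least three equally likely speeds: the slowest speed perishes and the second fastest can survive. Here we prove that $s_c>0$ in the original problem, together with the discrete counterpart of this inequality. We do not prove that $s_c<1$.

We follow the notation of \cite{discrete}. In the \emph{$(S,\mu)$-bullet process}, bullet $b_i$ is fired at time $i$, and the speeds $s(b_i)$ are independent with law $\mu$ on $S$. Every bullet involved in a collision is destroyed, even if there are more than two. A bullet \emph{survives} if it never collides, and \emph{perishes} otherwise. Set
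$$\theta(s)=\P[b_1\text{ survives}\mid s(b_1)=s],\qquad s_c=\inf\{s\colon \theta(s)>0\}.$$
The function $\theta$ is non-decreasing.

\begin{thm}\label{thm:main}
There is a constant $s_0>0$ with the following properties.
\begin{enumerate}[(i)]
\item If $\mu$ is uniform on $(0,1)$, then $\theta(s)=0$ for all $s\le s_0$. In particular $s_c>0$.
\item If $n\ge1$ and $\mu$ is uniform on $S=\{1/n,2/n,\dots,1\}$, then $\theta(s)=0$ for all $s\in S$ with $s\le s_0$.
\end{enumerate}
\end{thm}

The authors of \cite{discrete} ask where the transition lies for the set in (ii). Their theorem shows that one of its $n$ speeds perishes. Theorem~\ref{thm:main} raises this to $\lfloor s_0n\rfloor$, which is the largest possible order of growth. Our constant is very small and we have not tried to optimize it.

For some continuous laws the same argument gives both halves of the transition.

\begin{thm}\label{thm:both}
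Let $W$ be a sufficiently large multiple of $8$, and let $1/s(b_i)$ have law
\begin{equation}\label{eq:example}
(1-10^{-6})\Unif[W,W+1]+10^{-6}\Unif[1,2W].
\end{equation}
Then $\theta(s)=0$ if $1/s\ge1.65W$, and $\theta(s)\ge0.99$ if $1/s\le0.35W$. Thus $\mu$ has a density bounded above and below on $[1/(2W),1]$, and $s_c$ lies in the interior of this interval.
\end{thm}

\subsection{Applications to ballistic annihilation}

Exchanging time and distance turns $b_i$ into a particle that starts at site $i$ with velocity $1/s(b_i)$. The result is one-sided \emph{ballistic annihilation} \cite{discrete,arrows}. In that model one may reflect space or add a constant to all velocities without changing which particles collide. These symmetries convert our bounds for slow bullets into survival of fast bullets under a mirrored law. This is how we obtain the second half of Theorem~\ref{thm:both}. It also gives sets of equally likely speeds of which a positive proportion survive, where \cite{discrete} guarantees two.

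\begin{cor}\label{cor:mirror}
Let $\mu$ be uniform on $S=\{(n+1-n/k)^{-1}\colon 1\le k\le n\}$. Each of the $\lfloor s_0n\rfloor$ fastest speeds $s\in S$ has $\theta(s)\ge0.99$.
\end{cor}

The velocity law \eqref{eq:example} is symmetric about $W+1/2$. For centered symmetric laws, Sidoravicius and Tournier \cite{arrows} conjecture that particles with negative velocity can survive on the positive half-line. Theorem~\ref{thm:both} confirms this for the most negative velocities of one continuous law, with unit spacings.

\subsection{History}

The process comes from a puzzle of Wilson \cite{ibm}. Besides \cite{discrete}, the closest earlier result is in \cite{arrows}. It says that, with exponential spacings, the slower half of the speeds perish when $1/s(b_i)$ is bounded and symmetrically distributed. That symmetry fails for uniform speeds. Haslegrave, Sidoravicius and Tournier \cite{hst} located the transition for three symmetric velocities, and Junge and Lyu \cite{jl} bounded it for three asymmetric ones.

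For non-atomic speeds, Broutin and Marckert \cite{bm} found the law of the number of survivors among finitely many bullets. Meisel \cite{meisel} proved that $s_c$ is almost surely the limit superior of the speeds of the bullets that catch no earlier bullet when later ones are ignored. He records $0<s_c<1$ as a conjecture for uniform speeds, and his simulations give $s_c\approx0.75$. We know of no earlier proof of either inequality, nor of an earlier non-atomic law for which both phases were established.

Several of our tools are borrowed. Independence on the two sides of a trajectory underlies Piasecki's work \cite{piasecki} and is used throughout \cite{discrete,arrows,hst}. The cyclic counting in Lemma~\ref{lem:ring} follows Spitzer \cite{spitzer}, and Lemma~\ref{lem:finite} uses the argument behind McMillan's inequality for codes \cite{mcmillan}. That one extra bullet changes the number of survivors by at most one was observed in \cite{bm,meisel}. Proving survival by summing over the bullets that threaten the first one was proposed in \cite{meisel}.

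\subsection{Overview of proofs}

Let $a(U,x)$ be the probability that a first bullet of speed $1/U$ lives longer than $x$ seconds. The heart of the paper is the recursive inequality
$$a(U',N)\le N^{-800}\quad\Longrightarrow\quad a(U,N^{400})\le (N^{400})^{-800},\qquad U=\frac{U'}{1-(\log\log N)^{-2}},$$
which holds under side conditions given in Proposition~\ref{prop:step}. It is easy to start the recursion with $U'$ large. The losses in speed are summable, so the recursion ends at a positive speed.

The hypothesis says that bullets slower than $1/U'$ rarely live long. The first bullet can then survive a range of time scales only if, at most of those scales, the bullets behind it all destroy one another in time. We show that this is unlikely at a positive fraction of scales. A deterministic identity (Lemma~\ref{lem:keys}) cuts such a configuration into many tall blocks along parallel lines that no trajectory crosses. For lines of a fixed slope, successive blocks are independent. A count on the circle (Lemma~\ref{lem:ring}) shows that, for typical slopes and scales, a long run of tall self-annihilating blocks is improbable.

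Atoms obstruct the recursion at very late times. Section~\ref{sec:discrete} finishes the discrete case by a separate argument.

\section{A slow bullet does not survive}\label{sec:slow}

From now on the first bullet is $b_0$. Call $w_i=1/s(b_i)\ge1$ the \emph{pace} of $b_i$, and let $\nu$ be its law. Draw time horizontally and distance vertically, and refer to distance as \emph{height}. For $y,u\in\mathbb R$ let
$$L(y,u)=\{(y+uh,h)\colon h\ge0\}.$$
The \emph{trajectory} of $b_i$ is the closed part of $L(i,w_i)$ up to its collision, if there is one. Time and height both increase along trajectories, so collisions may be resolved in the order of either. A set of bullets \emph{touches} a line if one of its trajectories meets the line when that set is run alone.

We use the following fact constantly. Bullets on opposite sides of a line cannot interact before one of them reaches it. So the groups fired before and after time $y$ evolve as if alone until one of them touches $L(y,u)$. Likewise, while $b_i$ is alive, the later bullets evolve as if alone. In particular,
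$$a(U,x)=\P[b_1,b_2,\dots\text{ do not touch }L(0,U)\text{ by time }x],$$
and this is non-increasing in both arguments.

Let $U_0$ be a multiple of $4$ that exceeds a large absolute constant. We assume:
\begin{enumerate}[label=(A\arabic*)]
\item $\nu([U_0,\infty))\le10^{-4}$.
\item One of the following holds. In the \emph{continuous case}, $\nu$ has a density $g$ with $g(u)\ge(2U_0)^{-2}$ for $1\le u\le1.1U_0$ and $g(u)\le U_0u^{-2}$ for $u\ge U_0$; we then put $n=\infty$. In the \emph{discrete case}, $\nu$ is uniform on $\{n/k\colon1\le k\le n\}$ with $n\ge4U_0$.
\item $a(U_0,k)\le2(0.9)^k$ for all integers $0\le k\le U_0/4$.
\end{enumerate}
The letters $c$ and $C$ denote positive absolute constants.

\begin{lemma}\label{lem:base}
The laws in Theorem~\ref{thm:main} satisfy (A1)--(A3), provided $n\ge4U_0$ in part (ii).
\end{lemma}

\begin{proof}
Only (A3) needs an argument. Call a bullet quick if its speed is at least $1/4$. Suppose $L(0,U_0)$ is untouched by time $k$, where $1\le k\le U_0/4$. A quick bullet $b_i$ with $i<k$ would reach that line by time $i+1$, so it collides before time $i+1$. Its partner was fired earlier and is not quick, since earlier quick bullets are already gone. Hence at most half of $b_1,\dots,b_{k-1}$ are quick. Each is quick with probability at least $3/4$, so Chernoff's bound gives $a(U_0,k)\le(\sqrt3/2)^{k-1}$.
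\end{proof}

\subsection{Cutting along lines}

A \emph{word} is a finite, possibly empty, sequence of bullets fired at consecutive times and run alone. It is \emph{dead} if all of its bullets perish. Its height $\hgt$ is then that of its highest collision. Its \emph{gates} are the half-integers just before, between and just after its firing times. The empty word has one gate and height $0$.

Fix a word and a \emph{horizon} $t>0$, and ignore everything above height $t$. The first and last bullets of a collision trace two sides of a triangle, and all bullets fired between them die in that triangle. So the word splits into consecutive \emph{pieces}. Each piece is either the set of bullets in an outermost triangle or a single bullet that is still alive at the horizon. The \emph{apex} $(x_Q,h_Q)$ of a piece $Q$ is the top of its triangle, or the position of the single bullet at height $t$. Trajectories do not cross, so a piece no taller than $Q$ lies entirely on one side of $Q$.

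A gate $m$ is \emph{$u$-open} if no trajectory meets $L(m,u)$ at height at most $t$. An open gate never lies inside a piece. A \emph{$u$-block} is the part of the word between two consecutive $u$-open gates. The next lemma says that blocks cannot be too scarce when counted by height and integrated over $u$.

\begin{lemma}\label{lem:keys}
Fix a word with first and last gates $m_-<m_+$, and a horizon $t$. For all but finitely many $u$, one can assign to each $u$-block $B$ a point $y_B$ between its end gates and a height $h_B$ so that the following hold.
\begin{enumerate}[(a)]
\item The point $(y_B+uh_B,h_B)$ is the apex of a piece of $B$. The pair $(y_B,h_B)$ is determined by $u$, $t$ and the bullets of $B$.
\item There is a function $u(y)$ such that, for all measurable $\varphi\ge0$,
$$\int_{m_-}^{m_+}\varphi(y,u(y))\,dy=\int_{\mathbb R}\ \sum_{u\text{-blocks }B}h_B\,\varphi(y_B,u)\,du.$$
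\item Let $y$ lie strictly between the first and last firing times of some piece, and not be a gate. Then $u(y)\ge1$. If no bullet of pace greater than $U'>0$ is alive at time $y$, then also $u(y)\le U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a line $L(y,u)$ containing no apex, perform the following search. Compare the line with the apex of the tallest piece, taking the leftmost in case of a tie. If the line passes to the left of the apex, discard that piece and all pieces to its right. Otherwise discard it and all pieces to its left. Repeat with the remaining pieces. The search ends at a gate $\Phi(y,u)$. The function $\Phi$ is non-decreasing in $y$ and in $u$. Moreover, the piece immediately to the right of $\Phi(y,u)$ has its apex to the right of the line, and symmetrically on the left.

Exclude the finitely many $u$ for which some line $L(y,u)$ contains two apexes, or contains an apex and starts at a gate. We claim that a gate $m$ is $u$-open if and only if $\Phi(m,u)=m$. If $m$ is open, every comparison points toward $m$. Conversely, suppose $\Phi(m,u)=m$. Whenever the search turns left at $Q$, both the base and the apex of $Q$ lie to the right of $L(m,u)$. So $Q$ misses the line. The pieces discarded with $Q$ are no taller and lie to its right, so they miss the line too. Right turns are symmetric, and the claim follows.

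Call $y$ a \emph{crossing} for $u$ if $\Phi(y-,u)<y<\Phi(y+,u)$. The function $y\mapsto\Phi(y,u)-y$ has slope $-1$ and only upward jumps, and it has no jump at a gate. It is positive far to the left and negative far to the right. Its sign therefore changes alternately at open gates and at crossings, beginning and ending with an open gate. Thus each block $B$ contains exactly one crossing $y_B$, and there are no other crossings. Since $\Phi$ jumps at $y_B$, the line $L(y_B,u)$ passes through an apex, whose height we call $h_B$. This apex lies between the two open lines that bound $B$, so it belongs to $B$. For $y$ between the end gates of $B$, comparisons with pieces outside $B$ point toward $B$. Hence $\Phi(y,u)$ can be computed from $B$ alone. This proves (a).

For $y\in(m_-,m_+)$ not a gate, let $u(y)=\inf\{u\colon\Phi(y,u)>y\}$. This is finite, since $\Phi(y,u)=m_\pm$ as $u\to\pm\infty$. Apexes have positive height, so $\Phi(y\pm,u)=\Phi(y,u\pm)$. Therefore $y$ is a crossing for $u$ exactly when $u=u(y)$. Now partition $(m_-,m_+)$, up to a finite set, according to the apex on $L(y,u(y))$. On the part belonging to $Q$, substitute $y=x_Q-uh_Q$. The Jacobian is $h_Q$, and (b) follows.

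Finally, let $y$ be as in (c). If $\Phi(y,u)>y$, consider the piece immediately to the left of $\Phi(y,u)$. Its last bullet is fired after $y$ and ends to the left of $L(y,u)$, so it has pace less than $u$. Hence $u(y)\ge1$. If $\Phi(y,u)<y$ and $u>0$, consider the piece immediately to the right of $\Phi(y,u)$. Its first bullet is fired before $y$ and ends to the right of $L(y,u)$. So it has pace greater than $u$ and is alive at time $y$. This gives the upper bound.
\end{proof}

For a dead word we take the horizon above its height, unless another is specified. A \emph{$u$-strip} is a dead word whose first and last gates are $u$-open. In the discrete case we need one more way of cutting.

\begin{lemma}\label{lem:split}
In the discrete case, let $v<v'$ be consecutive paces in the support of $\nu$. Suppose a dead word with first gate $m_-$ does not touch $L(m_-,v)$. Then some gate $m$ splits it into a $v$-strip followed by a dead word that does not touch $L(m,v')$.
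\end{lemma}

\begin{proof}
Let $Q$ be a tallest piece of a nonempty dead word, and let $w>w'$ be the paces of the first and last bullets of $Q$. If $u\le w$, then every $u$-open gate of the word to the left of $Q$ is open for the whole word. Indeed, its line stays to the left of $Q$ up to height $h_Q$. If $u\ge w'$, the same holds for the word to the right of $Q$. One of the two cases always applies, so by induction every dead word has a $u$-open gate.

Let $m$ be the first $v'$-open gate of the given word, and let $X$ be the part before $m$. Then $m$ is the only $v'$-open gate of $X$. It suffices to show that a dead word with this property does not touch $L(m,v)$. We induct on the number of pieces. Take $Q,w,w'$ as above for $X$. We have $w<v'$, since otherwise there is a $v'$-open gate to the left of $Q$. So $w'<w\le v$, and $Q$ and the pieces to its left miss $L(m,v)$. Since $w'<v'$, the word to the right of $Q$ again has $m$ as its only $v'$-open gate, and the induction applies.
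\end{proof}

\subsection{Counting strips}

Define $N_0$ by $N_0^{-800}=2(0.9)^{U_0/4}$, and let $\tau_0=\log N_0$. Then $cU_0\le\tau_0\le U_0$. In this subsection and the next we fix $N\ge N_0$ and $U\in[U_0,1.1U_0]$, and put
$$\tau=\log N,\qquad T=N^{400},\qquad z=1-1/T.$$
Note that $U\le C\tau$ and that $\tau$ is large.

The \emph{weight} of a set $\mathcal A$ of words is $\sum_{k\ge0}\P[(w_1,\dots,w_k)\in\mathcal A]$. Its \emph{$z$-weight} is the same sum with a factor $z^k$. Let $Z_u(t)$ be the $z$-weight of the $u$-strips of height at most $t$, and let $Z_u=Z_u(\infty)$. Thus $1\le Z_u(t)\le T$.

A strip is uniquely a concatenation of \emph{irreducible} strips, meaning nonempty strips with no interior open gate. Conversely, any concatenation of $u$-strips is a $u$-strip. So if $\kappa_u(t)$ is the $z$-weight of the irreducible $u$-strips of height at most $t$, then
\begin{equation}\label{eq:renewal}
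Z_u(t)=\frac1{1-\kappa_u(t)}.
\end{equation}

\begin{lemma}\label{lem:ring}\leavevmode
\begin{enumerate}[(a)]
\item There is a non-decreasing function $e$ with values in $[0,\log T]$ such that
$$Z_u(t)/Z_u(h)\le\exp(e(t)-e(h))\qquad\text{for all $u$ and all $h\le t$.}$$
\item $\int_1^U\sqrt{Z_u}\,du\le8U_0^2\log T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeat a word of length $k$ periodically along $\mathbb Z$, and resolve the collisions in order of height. Call the result a \emph{$k$-ring}. Its law is invariant under shifts. The word $(w_1,\dots,w_k)$ is a $u$-strip of height at most $t$ exactly when its ring dies by height $t$ and has the gate $1/2$ open. By shift invariance,
$$\kappa_u(t)^j=\sum_{k\ge1}z^k\,\frac jk\,\P[\text{the $k$-ring dies by height $t$ and has $j$ open gates per period}].$$
Divide by $j$, sum over $j\ge1$ and use \eqref{eq:renewal} to get
$$\log Z_u(t)=\sum_{k\ge1}\frac{z^k}k\,\P[\text{the $k$-ring dies by height $t$ and has a $u$-open gate}].$$
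Part (a) follows with $e(t)=\sum_{k\ge1}\frac{z^k}k\P[\text{the $k$-ring dies by height }t]$.

If $(w_1,\dots,w_k)$ is a $w_{k+1}$-strip, then $b_{k+1}$ is the only survivor in its period of the $(k+1)$-ring. By shift invariance this has probability at most $1/(k+1)$. Hence
\begin{equation}\label{eq:cycle}
\int Z_u\,\nu(du)\le\sum_{k\ge0}\frac{z^k}{k+1}\le2\log T.
\end{equation}
In the continuous case, (b) follows from (A2) and $\sqrt{Z_u}\le Z_u$.

In the discrete case, let $v\le u\le v'$, where $v<v'$ are consecutive paces. By Lemma~\ref{lem:split}, a $u$-strip is a $v$-strip followed by a $v'$-strip. So $\sqrt{Z_u}\le\sqrt{Z_vZ_{v'}}\le(Z_v+Z_{v'})/2$. Also $v'-v=vv'/n\le2U^2/n$ when $v<U$. Summing over the gaps and using \eqref{eq:cycle} gives (b).
\end{proof}

Consider the nonempty $u$-strips of height at most $t$. Give each its $z$-weight multiplied by the height of its last irreducible factor. By \eqref{eq:renewal}, the total is
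\begin{equation}\label{eq:Gamma}
\Gamma_u(t):=Z_u(t)\int_0^t(\kappa_u(t)-\kappa_u(h))\,dh=\int_0^t\Bigl(\frac{Z_u(t)}{Z_u(h)}-1\Bigr)dh.
\end{equation}
Call $t$ \emph{good} if $T^{0.02}\le t\le T^{0.99}$ and $\int_1^U\Gamma_u(t)\,du\le\tau^{-1/2}Ut$. By the \emph{logarithmic measure} of a set we mean its measure under $dt/t$.

\begin{lemma}\label{lem:good}
The set of good $t$ has logarithmic measure at least $20\tau$.
\end{lemma}

\begin{proof}
Apply the rising sun lemma to $e$ as a function of $\log t$. Outside a set of logarithmic measure at most $(\log T)/1.1$, we have $e(t)-e(h)\le1.1\log(t/h)$ for all $0<h\le t$. Take such a $t$, and let $R=Z_u(t)/Z_u(rt)$ with $0<r\le1$. Then $1\le R\le r^{-1.1}$ by Lemma~\ref{lem:ring}(a), so
$$R-1\le10R^{0.9}(R^{0.1}-1)\le10r^{-0.99}\bigl(Z_u(t)^{0.1}-Z_u(rt)^{0.1}\bigr).$$
With $F(t)=U^{-1}\int_1^UZ_u(t)^{0.1}du$, this gives
$$\frac1{Ut}\int_1^U\Gamma_u(t)\,du\le10\int_0^1r^{-0.99}(F(t)-F(rt))\,dr.$$
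The function $F$ is non-decreasing. By H\"older's inequality and Lemma~\ref{lem:ring}(b), $F(\infty)\le(8U_0\log T)^{1/5}\le C\tau^{2/5}$. The integral of the right side above against $dt/t$ over $(0,\infty)$ is at most
$$10F(\infty)\int_0^1r^{-0.99}\log(1/r)\,dr\le C\tau^{2/5}.$$
So the right side exceeds $\tau^{-1/2}$ only on a set of logarithmic measure at most $C\tau^{9/10}$. What remains of $[T^{0.02},T^{0.99}]$ has logarithmic measure at least $(0.97-1/1.1)400\tau-C\tau^{9/10}\ge20\tau$.
\end{proof}

\subsection{Obtaining a recursive inequality}

Set
$$\Delta=(\log\tau)^{-2},\qquad U'=(1-\Delta)U,\qquad K=\Delta^{-12},\qquad\rho=3K/\Delta.$$
Throughout this subsection we assume that $U'\ge U_0$, that $\tau\le n^3$, and that
\begin{equation}\label{eq:hyp}
a(U',N)\le N^{-800},\qquad\sum_{0\le k\le T}a(U',k)\le21.
\end{equation}

Call a bullet \emph{slow} if its pace exceeds $U'$. Let $i+\sigma_i$ be the first time that $b_{i+1},b_{i+2},\dots$ touch $L(i,U')$. If $b_i$ is slow, then it is dead by time $i+\sigma_i$, whichever earlier bullets are present. Call $i$ \emph{rare} if $\sigma_i>N$. This event has probability at most $N^{-800}$ and depends only on the $w_j$ with $i<j\le i+N$.

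The first lemma handles one time scale.

\begin{lemma}\label{lem:scale}
Let $t$ be good and $x=\Delta Ut/K$. Fix an integer $0\le i_0\le x/\rho$, condition on the paces $w_i$ with $i\le x$, and run the bullets $b_i$ with $i>i_0$ alone. The probability that all of the following occur is at most $\tau^{-1/5}$.
\begin{enumerate}[(i)]
\item These bullets do not touch $L(0,U)$ by time $\rho x$.
\item Those fired by time $x/\rho$ are dead by time $x$.
\item No index in $(x/\rho,Kx]$ is rare.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $x\ge N^4$ and $Kx+Ut\le\rho x\le T$. We apply Lemma~\ref{lem:keys}, with horizon $t$, to the word of bullets with indices in $(i_0,\rho x]$. In Steps 1--3 we assume (i)--(iii).

\smallskip
\emph{Step 1: every bullet fired by time $Kx$ dies at height at most $t$.} A bullet covered by (ii) dies below height $x/U\le t$. Any other slow bullet dies within $N\le t$ seconds, by (iii). If $w_i\le U'$, then $L(i,w_i)$ meets $L(0,U)$ at height at most $Kx/(\Delta U)=t$. By (i), $b_i$ dies before it gets there.

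\smallskip
\emph{Step 2: there are many blocks.} By Step 1, every piece containing an index at most $Kx$ has at least two bullets. So the points of $[x,Kx]$ that lie between the first and last firing times of a piece have logarithmic measure at least $\frac12\log K-C/x$.

We remove from these the times at which a slow bullet is alive. The logarithmic measure removed is at most
$$\frac Nx+\sum_{x<i\le Kx}\frac{\zeta_i}i,\qquad\text{where }\zeta_i=\ind{w_i>U'}\min(\sigma_i,N).$$
The $\zeta_i$ with $i>x$ are unaffected by the conditioning, and $\E\zeta_i\le21\cdot10^{-4}$ by (A1) and \eqref{eq:hyp}. They are bounded by $N$ and independent at distances greater than $N$. So the sum has variance at most $CN^3/x\le C/N$. By Chebyshev's inequality it is at most $\frac1{10}\log K$, outside an event of probability $C/N$. Off that event, Lemma~\ref{lem:keys}(b) and (c) give
\begin{equation}\label{eq:many}
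\int_1^{U'}\sum_{B\colon y_B\in[x,Kx]}\frac{h_B}{y_B}\,du\ge\frac13\log K=4\log\frac1\Delta.
\end{equation}
The apex $(y_B+uh_B,h_B)$ of a block in this sum occurs by time $Kx+Ut$. By (i) it lies to the right of $L(0,U)$, so
\begin{equation}\label{eq:each}
\frac{h_B}{y_B}\le\frac1{U-u}.
\end{equation}

\smallskip
\emph{Step 3: many blocks are followed by tall strips.} Let $\epsilon=\tau^{-1/4}$. For a given $u$, list the blocks in \eqref{eq:many} from left to right as $B_1,\dots,B_q$. They are consecutive. All but $B_q$ end before time $Kx$, so by Step 1 they are irreducible $u$-strips of height at most $t$. Call $B_j$ \emph{followed} if
$$\sum_{j<j'<q}\hgt(B_{j'})>\Gamma_u(t)/\epsilon.$$
The blocks that are not followed form a final segment of the list. Bound the first and last of them by \eqref{eq:each}, and the others by $h_B/y_B\le\hgt(B)/x$. Since $t$ is good, their contribution to \eqref{eq:many} is at most
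$$\int_1^{U'}\Bigl(\frac2{U-u}+\frac{\Gamma_u(t)}{\epsilon x}\Bigr)du\le2\log\frac1\Delta+\tau^{-1/4}\frac K\Delta\le3\log\frac1\Delta.$$
So the followed blocks contribute at least $\log(1/\Delta)=\frac1{12}\log K$.

\smallskip
\emph{Step 4: followed blocks are unlikely.} We no longer assume (i)--(iii). Fix $u\in[1,U']$ and a gate $m\in(x,Kx]$. Run the bullets with indices in $(i_0,m)$ alone. If $m$ is $u$-open for them and is the right end of a block $B$, set $\omega(u,m)=\ind{y_B\in[x,Kx]}h_B/y_B$. Otherwise set $\omega(u,m)=0$.

Let $O(u,m)$ be the event that the bullets fired after $m$ do not touch $L(m,u)$ at height at most $t$. Its probability $\alpha_u$ does not depend on $m$, and bullets fired after time $\rho x$ do not affect it. If $\omega(u,m)>0$ and $O(u,m)$ occurs, then $B$ is a block of the whole word. So Lemma~\ref{lem:keys}(a) and (b) give the deterministic bound
\begin{equation}\label{eq:total}
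\int_1^{U'}\sum_m\omega(u,m)\mathbf 1_{O(u,m)}\,du\le\log K.
\end{equation}

Consider the integers $1\le k\le T$ such that the $k$ bullets after $m$ form a $u$-strip of height at most $t$ and $O(u,m+k)$ occurs. Let $\Sigma(u,m)$ be the sum, over these $k$, of the height of the last irreducible factor of the strip. The strip is independent of $O(u,m+k)$, and $z^k\ge1/4$. Hence $\E\Sigma(u,m)\le4\alpha_u\Gamma_u(t)$ by \eqref{eq:Gamma}, and
$$\P[\Sigma(u,m)>\Gamma_u(t)/\epsilon]\le4\epsilon\alpha_u.$$
Both $\Sigma(u,m)$ and $O(u,m)$ depend only on bullets fired after $m$, so they are independent of $\omega(u,m)$. With \eqref{eq:total}, this yields
$$\E\int_1^{U'}\sum_m\omega(u,m)\ind{\Sigma(u,m)>\Gamma_u(t)/\epsilon}\,du\le4\epsilon\int_1^{U'}\sum_m\alpha_u\E\omega(u,m)\,du\le4\epsilon\log K.$$
A followed block with right end $m$ has $\Sigma(u,m)>\Gamma_u(t)/\epsilon$. By Step 3 and Markov's inequality, (i)--(iii) have probability at most $48\epsilon+C/N\le\tau^{-1/5}$.
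\end{proof}

A scale can also be passed by sacrificing an old bullet that shields the first one. The second lemma limits the supply of these.

\begin{lemma}\label{lem:old}
Let $x\le T$ and $\ell\ge1$. Run $b_1,b_2,\dots$ alone. The probability that $L(0,U)$ is untouched by time $x$, and that at least $\ell$ bullets fired by time $x/\rho$ are alive at time $x$, is at most $(C/\ell+C/n)^\ell$.
\end{lemma}

\begin{proof}
Let $i_1<\dots<i_\ell$ be the first $\ell$ such indices, and let $i_0=0$. At time $x$ these bullets have strictly decreasing heights, all below $x/U$. In particular their paces exceed $U(1-1/\rho)\ge U'$. The word between $i_{j-1}$ and $i_j$ is dead by time $x$ and does not touch $L(i_{j-1},U')$. For given indices, this has probability at most $a(U',i_j-i_{j-1}-1)$. These $\ell$ events are independent of each other and of the speeds of $b_{i_1},\dots,b_{i_\ell}$. By \eqref{eq:hyp}, summing over the indices contributes at most $21^\ell$.

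It remains to bound the probability that the heights $s(b_{i_j})(x-i_j)$ are decreasing and below $x/U$. In the continuous case, (A2) shows that each has density at most $2U_0/x$ on $[0,x/U]$. So the probability is at most $2^\ell/\ell!$.

In the discrete case, write $s(b_{i_j})=\lceil n\xi_j\rceil/n$ with $\xi_j$ uniform on $(0,1)$. The variables $\xi_j(x-i_j)-jx/n$ have densities at most $2/x$. They must be decreasing and lie in an interval of length $x/U+\ell x/n$. So the probability is at most $(2+2\ell/n)^\ell/\ell!$. In both cases, $\ell!\ge(\ell/3)^\ell$ finishes the proof.
\end{proof}

\begin{prop}\label{prop:step}
Under the assumptions of this subsection, $a(U,T)\le T^{-800}$.
\end{prop}

\begin{proof}
Let $G=\lfloor20\tau/\log\rho\rfloor$. Since $\log\rho\le C\log\log\tau$, the ratio $G(\log\tau)/\tau$ tends to infinity with $\tau$. By Lemma~\ref{lem:good} and averaging, some geometric progression of ratio $\rho$ contains good heights $t_1<\dots<t_G$. Put $x_k=\Delta Ut_k/K$ and $x_{G+1}=\rho x_G\le T$.

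Run $b_1,b_2,\dots$ alone. A bullet is \emph{old at scale $k$} if it is fired by time $x_k/\rho$ and is alive at time $x_k$. Let $M_k$ be the number of these. Say that scale $k$ is \emph{passed} if (i)--(iii) of Lemma~\ref{lem:scale} hold with $t=t_k$ and with $i_0$ the index of the last old bullet, or $i_0=0$ if there is none. Say that it is \emph{spoiled} if $(x_k/\rho,x_{k+1}]$ contains a rare index. Let $\ell=\lfloor G/10^4\rfloor$. We bound three events.

First, a scale is spoiled with probability at most $TN^{-800}=1/T$. Scales in the same residue class modulo $3$ are spoiled independently. So more than $3000$ scales are spoiled with probability at most $3(G/T)^{1000}$.

Second, $\ell\ge\tau^{1/2}$ and $n\ge\tau^{1/3}$. By Lemma~\ref{lem:old}, the probability that $L(0,U)$ is untouched by time $T$ and $M_k\ge\ell$ for some $k\le G$ is at most $\exp(-cG\log\tau)$.

Third, the index $i_0$ at scale $k$ is determined by the bullets fired by time $x_k$. Whether the scale is passed is determined by those fired by time $\rho x_k\le x_{k+1}$. By Lemma~\ref{lem:scale} and successive conditioning, at least $G/2$ scales are passed with probability at most $2^G\tau^{-G/10}$.

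These three bounds sum to less than $T^{-800}$. It remains to show that one of the events occurs whenever $L(0,U)$ is untouched by time $T$. Suppose that the line is untouched and that the first two events fail. Let $k$ be an unspoiled scale. A bullet that is old at scale $k+1$ is slow and has lived longer than $N$ seconds, so its index is rare. It was therefore fired by time $x_k/\rho$, and so $M_{k+1}\le M_k$. If equality holds, the last old bullet at scale $k$, if there is one, lives through time $x_{k+1}$. The later bullets then evolve as if alone, and scale $k$ is passed.

Thus $M_k$ strictly decreases at every scale that is neither spoiled nor passed, and it increases only at spoiled scales. So at most $3000+3001\ell\le G/2$ scales are not passed, and the third event occurs.
\end{proof}

\subsection{Analyzing the recursive inequality}

Starting from $U_0$ and $N_0$, define
$$N_{j+1}=N_j^{400},\qquad\tau_j=\log N_j,\qquad U_{j+1}=\frac{U_j}{1-(\log\tau_j)^{-2}}.$$
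Since $\log\tau_j=\log\tau_0+j\log400$, we have $\sum_j(\log\tau_j)^{-2}\le C/\log\tau_0$. Hence $U_j\le1.1U_0$ for all $j$.

\begin{prop}\label{prop:iterate}
If $j=0$ or $\tau_{j-1}\le n^3$, then
$$a(U_j,N_j)\le N_j^{-800}\qquad\text{and}\qquad\sum_{0\le k\le N_{j+1}}a(U_j,k)\le21.$$
In the continuous case it follows that $\sum_{k\ge0}a(1.1U_0,k)\le21$.
\end{prop}

\begin{proof}
For $j=0$ the first bound follows from (A3), since $N_0\ge U_0/4$. If the first bound holds up to index $j$, then (A3) and monotonicity give
$$\sum_{0\le k\le N_{j+1}}a(U_j,k)\le20+N_0^{-799}+\sum_{i\le j}(N_{i+1}+1)N_i^{-800}\le21.$$
If also $\tau_j\le n^3$, then Proposition~\ref{prop:step} with $N=N_j$, $U'=U_j$ and $U=U_{j+1}$ gives the first bound for $j+1$. In the continuous case $n=\infty$, and we let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
Take $s_0=1/(4U_0)$. By Lemma~\ref{lem:base} and Proposition~\ref{prop:iterate}, a first bullet of speed at most $s_0$ has finite expected lifetime. So it perishes almost surely.
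\end{proof}

\section{The slowest discrete speeds do not survive}\label{sec:discrete}

In this section we are in the discrete case, where Proposition~\ref{prop:iterate} stops once $\tau_j$ exceeds $n^3$. That is far enough, because with finitely many speeds the dead words have finite total weight. Let $I_v$ be the weight of the dead words $(w_1,\dots,w_k)$ that touch neither $L(0,v)$ nor $L(k+1,v)$.

\begin{lemma}\label{lem:finite}
For each $v$ in the support of $\nu$ we have $I_v\le n$. The dead words have weight at most $n^n$. For each $\ell\ge0$, the words with at most $\ell$ survivors have weight at most $2^\ell\exp(n^3)$.
\end{lemma}

\begin{proof}
Concatenate any number of words counted by $I_v$, placing a bullet of pace $v$ after each. The added bullets are exactly the survivors, so the factors can be recovered from the result. Weight a word of length $k$ by an extra factor $r^k$, where $r<1$, and write $I_v(r)$ for the resulting total. Then $\sum_{j\ge0}(rI_v(r)/n)^j\le1/(1-r)$. So $rI_v(r)<n$, and letting $r\uparrow1$ gives $I_v\le n$.

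Let $v_1<\dots<v_n$ be the possible paces. No word touches the line of pace $v_1$ from its first gate, or the line of pace $v_n$ from its last gate. By repeated use of Lemma~\ref{lem:split}, a dead word is therefore a $v_1$-strip followed by a $v_2$-strip, and so on up to $v_n$. Every $v$-strip is counted by $I_v$, so the dead words have weight at most $n^n$.

The survivors of a word have non-decreasing paces and split it into dead words. A word between two survivors of equal pace $v$ is counted by $I_v$. Give each survivor an extra factor $1/2$. The total weight of all words is then at most
$$n^n\prod_v\Bigl(1+\frac1{2n}\sum_{j\ge0}\Bigl(\frac{I_v}{2n}\Bigr)^jn^n\Bigr)\le n^{n(n+1)}\le\exp(n^3).$$
This implies the last claim.
\end{proof}

Let $\D(U)$ be the weight of the dead words $(w_1,\dots,w_k)$ that do not touch $L(0,U)$. It is non-increasing in $U$ and at most $\sum_{k\ge0}a(U,k)$.

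\begin{prop}\label{prop:dead}
In the discrete case, $\D(4U_0)\le22$.
\end{prop}

\begin{proof}
Take the first $j$ with $\tau_j>n^3$, and put $N=N_j$, $U'=U_j$ and $x=N^4$. By Proposition~\ref{prop:iterate}, the bounds \eqref{eq:hyp} hold. So words of length at most $x$ contribute at most $21$.

Consider a longer word counted by $\D(4U_0)$. Let $i_1<\dots<i_\ell$ index the bullets fired by time $x/2$ and alive at time $x$. Put $i_0=0$. These bullets have pace greater than $2U_0\ge U'$. The collisions involving bullets with indices in $(i_\ell,x/2]$ occur by time $x$. Their triangles cover the indices in an interval $(i_\ell,i^*]$ with $x/2-1\le i^*\le x$. So the prefix ending at $i^*$ consists of $\ell+1$ dead words separated by $\ell$ bullets of pace greater than $U'$. None of these dead words touches the line of pace $U'$ from the preceding firing time.

Let $\Pi_\ell$ be the weight of such prefixes, and let $\eta=21\cdot10^{-4}$. By (A1) and \eqref{eq:hyp}, $\Pi_\ell\le21\eta^\ell$. If $\ell<N^2$, then one of the dead words has length between $N$ and $x$, so $\Pi_\ell\le(\ell+1)xN^{-800}\eta^\ell$. Hence $\sum_\ell2^\ell\Pi_\ell\le1/N$.

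We claim that the rest of the word, run alone, has at most $\ell$ survivors. Deleting the $\ell+1$ dead words does not affect the other bullets. Deleting one further bullet changes the number of survivors by at most one. To see this, follow the single bullet by which the two systems differ. If it meets exactly one other bullet, the difference passes to that bullet. If it meets two or more at once, the systems agree from then on. Deleting $b_{i_1},\dots,b_{i_\ell}$ in turn proves the claim.

By Lemma~\ref{lem:finite}, the long words contribute at most $\sum_\ell2^\ell\Pi_\ell\exp(n^3)\le\exp(n^3)/N\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (ii)]
If $n<4U_0$, no speed in $S$ is at most $s_0$. Otherwise Lemma~\ref{lem:base} applies. Suppose that some pace $w\ge4U_0$ in the support of $\nu$ has survival probability $p>0$, and take the largest such $w$. Give $b_0$ this pace.

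If $b_0$ survives and every later bullet perishes, then $(w_1,\dots,w_k)$ is dead for infinitely many $k$. This has probability zero by Lemma~\ref{lem:finite} and the Borel--Cantelli lemma. So when $b_0$ survives there is almost surely a next survivor $b_{k+1}$. Its pace is at least $w$, and almost surely equals $w$ by maximality. The word $(w_1,\dots,w_k)$ is counted by $I_w$, and the bullets after $b_{k+1}$ do not touch $L(k+1,w)$. By independence and Proposition~\ref{prop:dead},
$$p\le I_w\cdot\frac1n\cdot p\le\frac{22}n\,p<p,$$
which is a contradiction.
\end{proof}

\section{Applications to ballistic annihilation}

Let $U_*=1.1U_0$ in the continuous case and $U_*=4U_0$ in the discrete case. Propositions~\ref{prop:iterate} and~\ref{prop:dead} show that $\D(U_*)\le22$ under (A1)--(A3).

\begin{lemma}\label{lem:mirror}
Assume (A1)--(A3), and suppose $\nu$ is supported on $[1,V]$. In the bullet process with paces $V+1-w_i$, a first bullet of pace $V+1-w$ with $U_*\le w\le V$ survives with probability at least $0.99$.
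\end{lemma}

\begin{proof}
First fire $b_1,\dots,b_k$ with the original paces, and set $w_k=w$. Suppose that $b_k$ collides, and let $b_i$ be the latest other bullet in that collision. Then $w_i>w$. The bullets between $b_i$ and $b_k$ form a dead word that does not touch $L(i,w_i)$, and hence does not touch $L(i,U_*)$. Summing over $i$, we see that $b_k$ perishes with probability at most $\nu((w,\infty))\D(U_*)\le0.01$.

The map $(x,h)\mapsto(k+1+(V+1)h-x,h)$ preserves heights and sends $L(i,w_i)$ to $L(k+1-i,V+1-w_i)$. It therefore preserves collisions. So in the mirrored process with $k$ bullets, the first one perishes with probability at most $0.01$. A bullet that perishes in the infinite process also perishes for all large $k$. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mirror}]
There is nothing to prove if $n<4U_0$. Otherwise apply Lemma~\ref{lem:mirror} to the discrete case, with $V=n$ and $w=n/k$ for $k\le s_0n$.
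\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:both}]
Let $\nu$ be the law \eqref{eq:example} and $U_0=1.5W$. Conditions (A1) and (A2) hold for large $W$. Condition (A3) is trivial for $k\le3$, so let $4\le k\le U_0/4$.

Call a bullet central if its pace is in $[W,W+1]$. Suppose $L(0,U_0)$ is untouched by time $k$. A central bullet $b_i$ with $i\le k/4$ would reach that line by time $4i\le k$, at height at most $1/4$. So it collides before then. Two central bullets cannot meet below height $1$, and triple collisions have probability zero. Its partner is therefore one of the non-central bullets among $b_1,\dots,b_k$. It follows that at least $\lfloor k/4\rfloor/2\ge k/14$ of these $k$ bullets are non-central. This has probability at most $2^k10^{-6k/14}\le(0.9)^k$, which proves (A3).

Proposition~\ref{prop:iterate} now shows that paces of at least $1.1U_0=1.65W$ perish almost surely. The law $\nu$ is invariant under $w\mapsto2W+1-w$. So Lemma~\ref{lem:mirror} with $V=2W$ shows that paces in $[1,0.35W]$ survive with probability at least $0.99$. Smaller paces follow by monotonicity.
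\end{proof}

\end{document}
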